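\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\NE}{\mathrm{NE}}
\DeclareMathO\Fl{F\ell}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
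\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Multiplicities of Schubert varieties]{Multiplicities of Schubert varieties depend on the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the multiplicity of a Schubert variety in the complete flag variety is not determined by its permutation. For every prime $p$ there is a permutation of size $O((\log p)^3)$ whose Schubert variety has strictly larger multiplicity in characteristic $p$ than in characteristic zero. Hence no rule for multiplicities, by pattern avoidance or otherwise, holds over all fields. We deduce this from a universality theorem: up to smooth morphisms and a nilpotent thickening, the normal cone of every affine scheme of finite type over $\Z$ appears in the tangent cone of a Schubert variety. In particular, these tangent cones have components of arbitrarily large multiplicity, and their reductions exhibit every reduced complete intersection singularity defined over $\Z$.
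\end{abstract}

\maketitle

\section{Introduction}

Let $\Fl(n)$ be the variety of complete flags $V_\bullet$ in $\K^n$, where $\K$ is an algebraically closed field, and let $E_\bullet$ be the standard flag. The Schubert variety of a permutation $w\in\mfS_n$ is
$$X_w:=\{V_\bullet\in\Fl(n)\ |\ \dim(E_i\cap V_j)\geq r_w[i,j]\ \text{ for all } i,j\},$$
with $r_w[i,j]$ the number of $k\leq j$ such that $w(k)\leq i$. No point of $X_w$ has larger Hilbert--Samuel multiplicity than $E_\bullet$, and we call the multiplicity at $E_\bullet$ the \textbf{multiplicity} of $X_w$. It depends only on $w$ and on the characteristic $p\geq 0$ of $\K$, so we denote it by $\mult_p(w)$. The purpose of this paper is to show that it really does depend on $p$.

\begin{theorem}\label{T:main}
There is a constant $c$ with the following property. For every integer $N\geq 2$ there is a permutation $w\in\mfS_n$, with $n\leq c(\log N)^3$, such that
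$$\mult_p(w)>\mult_0(w)\qquad\text{for every prime $p$ dividing $N$.}$$
\end{theorem}

Much of the geometry of $X_w$ can be read from the permutation alone. Pattern avoidance decides whether $X_w$ is smooth \cite{LS90}, Gorenstein \cite{WY06} or a local complete intersection \cite{UW13}. Alland and Richmond show, over any $\K$, that it also decides whether a projection to a Grassmannian makes $X_w$ a fiber bundle \cite{AR18}. The singularity at a generic point of each component of the singular locus has a description that holds in all characteristics \cite{Co03} (see also \cite{Ma01}). Combinatorial formulas for multiplicities are known for Grassmannians \cite{LW90,RZ01}, for covexillary permutations \cite{LY12}, and at points whose Kazhdan--Lusztig ideal is homogeneous \cite{WY12}. Finding such a formula for all Schubert varieties is a long-standing problem \cite{WY08,LY12}. Theorem \ref{T:main} shows that there is none which is valid over all fields. We know of no earlier example in which the multiplicity of a point on a Schubert variety varies with the characteristic. The closest result in spirit is Williamson's construction of large torsion in the intersection cohomology of complex Schubert varieties \cite{Wi17}. There the field of coefficients varies, while here it is the ground field.

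\subsection{Universality of tangent cones}

Throughout the paper, $R$ is either $\Z$ or a field, and schemes are locally of finite type over $R$. For a closed subscheme $Y\subseteq M=\Spec A$ with ideal $I$, the deformation to the normal cone is
$$D(Y,M):=\Spec A[\tau,I/\tau],\qquad\text{where}\quad A[\tau,I/\tau]\subseteq A[\tau,\tau^{-1}].$$
Let $C^m(Y,M)$ be its closed subscheme $\tau^m=0$. Thus $C(Y,M):=C^1(Y,M)$ is the normal cone of $Y$, and $C^m(Y,M)$ is a nilpotent thickening of it. The normal cone of an $R$-point is its tangent cone. Schubert varieties are defined over $\Z$, and we write $C_{w,R}$ for the tangent cone of $X_{w,R}$ at $E_\bullet$.

\begin{definition}
A scheme $S$ \textbf{occurs in} a scheme $S'$ if there is a scheme $T$ with a smooth surjective morphism $T\to S$ and a smooth morphism $T\to S'$.
\end{definition}

This relation is transitive. It implies that every singularity of $S$ is a singularity of $S'$, in the sense of Vakil's ``Murphy's law'' \cite{Va06}.

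\begin{theorem}\label{T:main2}
Let $Y\subseteq\A^k_\Z$ be a closed subscheme. For every sufficiently large $m$ there is a permutation $w\in\mfS_n$, with $n\leq cm^3$ for an absolute constant $c$, such that $C^m(Y_R,\A^k_R)$ occurs in $C_{w,R}$, both for $R=\Z$ and for every field $R$.
\end{theorem}

The proof passes through the schemes of commuting linear maps on a rectangular grid. A graded form of the ADHM construction \cite{ADHM,Na99} shows that the normal cone of every such scheme occurs in some $C_{w,R}$. We then build a grid whose normal cone records the projective classes of many products taken from one chain of $3\times3$ matrices. When the matrices degenerate, these classes detect arbitrary incidences between points and lines in the plane. The idea that degenerating tuples of matrices encode arbitrary configurations goes back to Lafforgue \cite{La03}. The universality of configurations is due to von Staudt and Mn\"ev \cite{Mn88}; see \cite{La03,LV13} for schemes.

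\subsection{Applications}

The survey \cite{AB16} asks whether the Schubert varieties of multiplicity at most $k$ can be characterized by pattern avoidance. Taking $k=\mult_0(w)$ in Theorem \ref{T:main} gives the following.

\begin{cor}\label{C:patterns}
For every prime $p$ there is an integer $k$ such that the sets $\{w\ |\ \mult_p(w)\leq k\}$ and $\{w\ |\ \mult_0(w)\leq k\}$ are different. In particular, no single list of patterns characterizes multiplicity at most $k$ over all fields.
\end{cor}

Theorem \ref{T:main2} also has consequences over a fixed field, including $\mathbb{C}$.

\begin{cor}\label{C:cones}
Let $\K$ be any algebraically closed field.
\begin{enumerate}
\item Tangent cones of Schubert varieties over $\K$ can be nonreduced, with irreducible components of arbitrarily large multiplicity.
\item If $Y\subseteq \A^k_\Z$ and $Y_\K$ is a reduced local complete intersection, then $Y_\K$ occurs in $(C_{w,\K})_{\mathrm{red}}$ for some $w$.
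\end{enumerate}
\end{cor}

For covexillary permutations, Li and Yong compute multiplicities by degenerating the tangent cone to a Stanley--Reisner scheme \cite{LY12}. By part (1), no such degeneration exists in general. Every $X_w$ is also a Schubert variety of a symplectic and of an orthogonal flag variety, so all of these statements carry over to the other classical types. Our results do not exclude a formula for $\mult_0$ alone, and the permutations we construct are large (see Example \ref{Ex:Fano}).

\section{Preliminaries}

We use the following standard properties of $D(Y,M)$ (see \cite[Chapter 5]{Fu98}). If $I=(f_1,\ldots,f_k)$, then $D(Y,M)$ is the scheme-theoretic closure of the locus $\tau\neq0$ in
$$\{f_1=\tau t_1,\ \ldots,\ f_k=\tau t_k\}\subseteq M\times\A^k\times\A^1.$$
Such closures commute with flat base change. Hence $D(Y,M)$ commutes with pullback along a smooth morphism $M'\to M$. We also have $D(Y\times 0,M\times\A^l)=D(Y,M)\times\A^l$. If $s$ is an $R$-point of a subscheme $S$ of affine space, then $D(s,S)$ is the closure of the locus $\tau\neq 0$ in $\{(G,\tau)\ |\ s+\tau G\in S\}$. A smooth morphism that carries one $R$-point to another induces a smooth surjection of tangent cones. We sometimes call the deformation parameter $\eps$ instead of $\tau$.

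The first lemma is a form of the fact that normal cones are intrinsic \cite{BF97}.

\begin{lemma}\label{L:intrinsic}
Let $Y\subseteq M$ and $Y'\subseteq M'$ be closed subschemes of smooth $R$-schemes. If $Y$ occurs in $Y'$, then $C^m(Y,M)$ occurs in $C^m(Y',M')$ for every $m$.
\end{lemma}

\begin{proof}
Suppose first that $T\subseteq M''$ is closed and that $\pi:M''\to M$ is a smooth morphism which restricts to a smooth morphism $T\to Y$. Locally, $T$ is cut out in $\pi^{-1}(Y)$ by $l$ functions with independent relative differentials. Lifting them gives a smooth morphism $M''\to M\times\A^l$ under which $T$ is the preimage of $Y\times0$. Hence $C^m(T,M'')\to C^m(Y,M)$ is smooth, and its image is the whole part lying over $\pi(T)$.

Now let $T\to Y$ and $T\to Y'$ be as in the definition. We may treat the members of an affine cover of $T$ separately, so assume $T\subseteq\A^l$. Embed $T$ in $M'':=\A^l\times M\times M'$ as a graph, and apply the previous paragraph to both projections.
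\end{proof}

Let $M_w$ be the scheme of $n\times n$ matrices in which, for all $i,j$, the submatrix with rows $>i$ and columns $\leq j$ has rank at most $j-r_w[i,j]$. Here and below a rank inequality means the vanishing of minors. The scheme $M_w$ is flat over $\Z$, and over every field it is the reduced closure of $BwB$, where $B$ is the group of invertible upper triangular matrices \cite{Fu92,KM05}. Its invertible matrices form the preimage of $X_w$ in $\GL_n$. If $P,Q\supseteq B$ are block triangular subgroups and $w$ is the longest permutation in $QwP$, then the conditions at the boundaries of the blocks suffice to define $M_w$, because they include Fulton's essential set \cite{Fu92}. We identify a neighborhood of $E_\bullet$ in $\Fl(n)$ with the lower unitriangular matrices.

The next lemma is an instance of Hironaka's principle that equimultiplicity along a subscheme forces the fibers of the normal cone to have constant dimension.

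\begin{lemma}\label{L:jump}
If a nonempty open subset of $C_{w,\Z}$ lies over the prime $p$, then $\mult_p(w)>\mult_0(w)$.
\end{lemma}

\begin{proof}
Let $\ell=\dim X_w$. Let $A$ be the coordinate ring of $X_{w,\Z}$ in the chart above, let $\mfm$ be the ideal of $E_\bullet$, and put $A_j:=\mfm^j/\mfm^{j+1}$. The cone $C_{w,\Z}=\Spec\bigoplus A_j$ is a Cartier divisor in an integral scheme of dimension $\ell+2$. So it has pure dimension $\ell+1$, and by hypothesis one of its components lies over $p$. Therefore $\dim (A_j\otimes\F_p)$ grows at least like $j^\ell$, whereas $\dim(A_j\otimes\Q)=O(j^{\ell-1})$.

For a finitely generated abelian group $H$, the difference $\dim(H\otimes\F_p)-\dim(H\otimes\Q)$ is the dimension of the subgroup of $H$ killed by $p$. It can only increase when we pass from $A_j$ to the larger group $A/\mfm^{j+1}$. Hence
$$\dim (A/\mfm^{j+1}\otimes\F_p)-\dim (A/\mfm^{j+1}\otimes\Q)\geq \gamma j^\ell$$
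for some $\gamma>0$ and all large $j$. The left side is $(\mult_p(w)-\mult_0(w))j^\ell/\ell!+O(j^{\ell-1})$.
\end{proof}

We now introduce grids. A \textbf{dimension vector} is a finitely supported function $d:\Z^2\to\Z_{\geq0}$, and $|d|$ is the sum of its values. Put $V_z:=R^{d_z}$, and let $\Rep_d$ be the affine space of all collections of linear maps
$$a_z:V_z\to V_{z+(1,0)},\qquad b_z:V_z\to V_{z+(0,1)}\qquad(z\in\Z^2).$$
We omit subscripts that are determined by the context. The commutators $\mu_z:=ba-ab:V_z\to V_{z+(1,1)}$ define a morphism $\mu$ from $\Rep_d$ to a linear space $\mathcal F_d$. The \textbf{commuting scheme} is $Z_d:=\mu^{-1}(0)$. It is stable under $G_d:=\prod_z\GL(V_z)$.

A \textbf{rectangle} is a product $I\times J\subset\Z^2$ of two intervals. It defines a point of a commuting scheme, with a space of rank one at each of its vertices and identity maps between them. At a direct sum $o$ of rectangles, the differentials of the action and of $\mu$ form a complex
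\begin{equation}\label{Eq:complex}
\operatorname{Lie}G_d\longrightarrow\Rep_d\xrightarrow{\ d\mu_o\ }\mathcal F_d
\end{equation}
in degrees $0,1,2$. To describe its cohomology over a field, recall the groups $\Hom$ and $\Ext$ between two intervals $I=[\alpha,\beta]$ and $I'=[\alpha',\beta']$, viewed as representations of the quiver $\cdots\to0\to1\to\cdots$. Both have dimension at most one, and
\begin{equation}\label{Eq:intervals}
\begin{aligned}
\Hom(I,I')\neq0&\iff \alpha'\leq\alpha\leq\beta'\leq\beta,\\
\Ext(I,I')\neq0&\iff \alpha<\alpha'\leq\beta+1\leq\beta'.
\end{aligned}
\end{equation}
The first is spanned by the identity on $I\cap I'$, and the second by the class of the edge $\alpha'-1\to\alpha'$.

\begin{lemma}\label{L:Kunneth}
Over a field, each ordered pair of summands $(I\times J,\,I'\times J')$ of $o$ contributes
$$\big(\Ext(I,I')\otimes\Hom(J,J')\big)\oplus\big(\Hom(I,I')\otimes\Ext(J,J')\big)$$
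to $H^1$ of \eqref{Eq:complex}, and $\Ext(I,I')\otimes\Ext(J,J')$ to $H^2$.
\end{lemma}

\begin{proof}
The complex is a direct sum over ordered pairs. Up to signs, each summand is the tensor product of the two-term complexes that compute $\Hom$ and $\Ext$ for $(I,I')$ and for $(J,J')$. Now apply the K\"unneth formula.
\end{proof}

Finally, we need incidence schemes. A \textbf{configuration} is a connected bipartite graph on $\{1,\ldots,m\}$, $m\geq2$, whose two classes are called lines and points, with all lines numbered before all points. To a line $i$ and a point $j$ we attach the matrices of indeterminates
$$U_i=\begin{pmatrix}1&\xi_i&\xi_i'\\0&1&0\\0&0&1\end{pmatrix},\qquad
U_j=\begin{pmatrix}1&0&\xi_j\\0&1&\xi_j'\\0&0&1\end{pmatrix}.$$
The kernel of the first row of $U_i$ is a line in $\mathbb P^2$, and the kernel of the first two rows of $U_j$ is a point. They are incident exactly when $\delta_{ij}:=(U_iU_j^{-1})_{13}$ vanishes. The \textbf{incidence scheme} $\mathcal I\subseteq\A^{2m}$ is defined by $\delta_{ij}=0$ for all edges $(i,j)$.

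Every $Y\subseteq\A^k_\Z$ is defined by equations $f=g$ in which $f$ and $g$ are built from $0$, $1$ and the variables by the operation $(\alpha,\beta,\gamma)\mapsto\alpha\gamma+\beta$. The \textbf{size} of such a presentation is one plus the total number of variables, equations and operations. The following is von Staudt's construction (compare \cite{LV13}).

\begin{lemma}\label{L:Staudt}
There is a constant $c$ such that, if $Y$ has a presentation of size $L$ and $m\geq cL$, then $Y$ occurs in the incidence scheme of a configuration with $m$ vertices and at most $3m$ edges.
\end{lemma}

\begin{proof}
We work first with arbitrary points and lines of $\mathbb P^2$. Start with four points in general position. Up to a unique element of $\PGL_3$, they are $(0,0)$, $(1,1)$ and the horizontal and vertical points at infinity. Joining them gives the line at infinity, the diagonal, and the lines $x=0$ and $x=1$. A number $\alpha$ is represented by the line $x=\alpha$. For each variable we add a line through the vertical point at infinity, subject to the open condition that it is not the line at infinity.

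The line $x=\alpha$ gives the point $(\alpha,\alpha)$ of the diagonal and then the line $y=\alpha$, and conversely. From $\alpha,\beta,\gamma$ we construct in turn the points $(1,\alpha)$ and $(0,\beta)$, the line $y=\alpha x$, its point at infinity, the line $y=\alpha x+\beta$, the point $(\gamma,\alpha\gamma+\beta)$, and the lines $y=\alpha\gamma+\beta$ and $x=\alpha\gamma+\beta$. Each step adds a new vertex with two edges. It joins two points, or intersects two lines, that are distinct for all values of $\alpha,\beta,\gamma$ in all fields. So the new element is determined scheme-theoretically by its two incidences. To impose $f=g$, construct the point $(f,g)$ and require it to lie on the diagonal. To reach exactly $m$ vertices, add free points on the diagonal.

An open subscheme of the resulting scheme of points and lines is isomorphic to $\PGL_3\times Y\times(\mathbb P^1)^l$. Its geometric fibers over $Y$ are stable under $\PGL_3$, so each of them meets the chart $\A^{2m}$.
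\end{proof}

\section{Proofs of the main theorems}

The proof of Theorem \ref{T:main2} is a chain of four propositions. All permutations and dimension vectors that we construct are independent of $R$.

\begin{prop}\label{P:ADHM}
Let $d$ be a nonzero dimension vector and $n=2|d|$. There are $v,w\in\mfS_n$, with the permutation matrix $v$ in $M_w$, such that $C(Z_d,\Rep_d)$ occurs in $C(v,M_w)$.
\end{prop}

\begin{proof}
For $z\in\Z^2$ let $F_z$ be a free module of rank $d_z+d_{z+(1,1)}$. Then $F:=\bigoplus F_z$ has rank $n$. Write $u\ll u'$ if both coordinates of $u$ are strictly smaller than those of $u'$, and put $\mfn:=\bigoplus_{u\ll u'}\Hom(F_u,F_{u'})$. A vertex $z=(\alpha,\beta)$ determines three quadrants:
\begin{gather*}
\SW(z):=\{u\ |\ u_1<\alpha,\ u_2<\beta\},\qquad \NW(z):=\{u\ |\ u_1<\alpha,\ u_2\geq\beta\},\\
\NE(z):=\{u\ |\ u_1\geq\alpha,\ u_2\geq\beta\}.
\end{gather*}
For $G\in\mfn$ and a scalar $\eps$, let $S_z:F_{\SW(z)}\to F_{\NE(z)}$ be the map with blocks
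$$S_z[u',u]:=\sum(-\eps)^l\,G_{u'x_l}G_{x_lx_{l-1}}\cdots G_{x_1u},$$
the sum being over all $l\geq0$ and all chains $u\ll x_1\ll\cdots\ll x_l\ll u'$ with $x_1,\ldots,x_l\in\NW(z)$. Let $\mathcal Y\subseteq\mfn\times\A^1$ be the locally closed subscheme on which every $S_z$ has constant rank $d_z$. Let $\mathcal Z$ be the scheme of tuples $(a,b,i,j,\eps)$, where $(a,b)\in\Rep_d$, each $i_z:F_z\to V_{z+(1,1)}$ is surjective, each $j_z:V_z\to F_z$ is split injective, and
\begin{equation}\label{Eq:ADHM}
\mu_z=-\eps\, i_zj_z\qquad\text{for all } z.
\end{equation}

\textbf{Step 1:} We show that $\mathcal Z$ is a principal $G_d$-bundle over an open subscheme of $\mathcal Y$. Given $(G,\eps)$ and $z=(\alpha,\beta)$, define maps from $F_{\NE(z)}$ to $F_{\NE(z+(1,0))}$ and to $F_{\NE(z+(0,1))}$ by
$$(\tilde a\,\xi)_{u'}:=\xi_{u'}-\eps\sum_{h\geq\beta}G_{u',(\alpha,h)}\,\xi_{(\alpha,h)},\qquad(\tilde b\,\xi)_{u'}:=\xi_{u'}.$$
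Also put $\tilde\jmath_z\xi:=\xi_z$, and let $\tilde\imath_z:=(G_{u'z})_{u'}$, which is the column $S_{z+(1,1)}[\,\cdot\,,z]$. It is immediate that $\tilde b\tilde a-\tilde a\tilde b=-\eps\,\tilde\imath_z\tilde\jmath_z$. In a chain in $\NW(z+(1,0))$ only the last element can lie outside $\NW(z)$, and in a chain in $\NW(z)$ only the first can lie outside $\NW(z+(0,1))$. Therefore, for $u\in\SW(z)$,
\begin{align}
\tilde a\,S_z[\,\cdot\,,u]&=S_{z+(1,0)}[\,\cdot\,,u],\label{Eq:right}\\
\tilde b\,S_z[\,\cdot\,,u]&=S_{z+(0,1)}[\,\cdot\,,u]-\eps\sum_{h<\alpha}S_{z+(0,1)}[\,\cdot\,,(h,\beta)]\,G_{(h,\beta),u}.\notag
\end{align}
So on $\mathcal Y$ the four maps restrict to the vector bundles $\im S_z$, and they satisfy \eqref{Eq:ADHM}. On the open set where the restrictions of $\tilde\imath$ and $\tilde\jmath$ have full rank, a choice of bases for these bundles gives a point of $\mathcal Z$. Moving up and then to the right, we recover $G$ from this point:
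\begin{equation}\label{Eq:recover}
G_{u'u}=j_{u'}\,a^{u'_1-u_1-1}\,b^{u'_2-u_2-1}\,i_u.
\end{equation}

Conversely, take a point of $\mathcal Z$ and define $G$ by \eqref{Eq:recover}. Let $J_z:V_z\to F_{\NE(z)}$ have components $j_{u'}a^{u'_1-\alpha}b^{u'_2-\beta}$. It is split injective, since one component is $j_z$. Clearly $Jb=\tilde bJ$, $Ji=\tilde\imath$ and $j=\tilde\jmath J$. Equation \eqref{Eq:ADHM} gives
$$b^ka=ab^k-\eps\sum_{l=0}^{k-1}b^{k-1-l}\,i\,j\,b^l,$$
and hence $Ja=\tilde aJ$. We claim that
$$S_z[\,\cdot\,,u]=J_z\,a^{\alpha-u_1-1}\,b^{\beta-u_2-1}\,i_u\qquad\text{for } u\in\SW(z).$$
For $\alpha=u_1+1$ this is \eqref{Eq:recover}, and the general case follows from \eqref{Eq:right} by induction on $\alpha$. Since $i_{z-(1,1)}$ is surjective, $J_z$ identifies $V_z$ with $\im S_z$. Thus $(G,\eps)\in\mathcal Y$, and the two constructions are mutually inverse.

\textbf{Step 2:} We interpret $\mathcal Y$ in terms of $M_w$. Let $P\subseteq\GL(F)$ be the stabilizer of the subspaces $\bigoplus_{u_1<\alpha}F_u$, and $Q$ that of the subspaces $\bigoplus_{u_2<\beta}F_u$. For $g\in\GL(F)$ let $g_z$ be the block of $g$ from $F_{\SW(z)}\oplus F_{\NW(z)}$ to $F_{\NW(z)}\oplus F_{\NE(z)}$. The ranks of the $g_z$ determine the double coset $QgP$. If $g=1+\eps G$, then the block of $g_z$ from $F_{\NW(z)}$ to itself is invertible, with Schur complement $\eps S_z$.

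Take $a=b=0$, $j_z=\binom10$ and $i_z=(0\ \ 1)$. This is a point of $\mathcal Z$ for every $\eps$. So over every field the equalities $\rank g_z=\rank F_{\NW(z)}+d_z$ define a nonempty double coset, whose closure contains $1$. Order the standard basis of $F$ by first coordinates in the source and by second coordinates in the target. Then $P$ and $Q$ contain $B$, the identity of $F$ becomes a permutation matrix $v$, and the closure of the double coset is $M_w$, where $w$ is its longest permutation.

Let $N:=M_w\cap(1+\mfn)$. Over $\eps\neq0$, the scheme $\mathcal Y$ is the open part of $\{1+\eps G\in N\}$ where $\rank S_z\geq d_z$ for all $z$. Hence the closure in $\mathcal Y$ of the locus $\eps\neq0$ is an open subscheme of $D(1,N)$. Since $\operatorname{Lie}P+\operatorname{Lie}Q+\mfn=\operatorname{End}F$, the multiplication map $Q\times N\times P\to M_w$ is smooth at the identity. So $C(1,N)$ occurs in $C(v,M_w)$.

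\textbf{Step 3:} Setting $t_z:=-i_zj_z$ maps $\mathcal Z$ to the scheme $\{\mu=\eps t\}\subseteq\Rep_d\times\mathcal F_d\times\A^1$. This map is smooth because $j_z$ is split injective. It is surjective because we can take $j_z=\binom10$ and $i_z=(-t_z\ \ 1)$. The closure of the locus $\eps\neq0$ in the target is $D(Z_d,\Rep_d)$. Therefore the closure of that locus in $\mathcal Z$ is smooth and surjective over $D(Z_d,\Rep_d)$, and smooth over $D(1,N)$. Setting $\eps=0$ shows that $C(Z_d,\Rep_d)$ occurs in $C(1,N)$.
\end{proof}

The next proposition moves an arbitrary tangent cone to the standard flag.

\begin{prop}\label{P:identity}
Let $v,w\in\mfS_n$ with $v\in M_w$. There is $w'\in\mfS_{3n}$ such that $C(v,M_w)$ occurs in $C_{w',R}$.
\end{prop}

\begin{proof}
Divide $g\in\GL_{3n}$ into nine blocks $g_{kl}$ of size $n\times n$. The conditions
$$g_{31}\in M_v,\qquad (g^{-1})_{31}\in M_w$$
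are invariant under upper triangular matrices on both sides. So they define a closed subscheme $\mathcal X\subseteq\Fl(3n)$ that is stable under the Borel subgroup. Let $g=1+\eps G$ be lower unitriangular, with diagonal blocks $L_1,L_2,L_3$. Then $g_{31}=\eps G_{31}$ and
$$(g^{-1})_{31}=-\eps L_3^{-1}(G_{31}-\eps G_{32}L_2^{-1}G_{21})L_1^{-1}=-\eps(G_{31}+\eps\Phi),$$
where $\Phi$ is a polynomial in $G$ and $\eps$. It is the sum of $-L_3^{-1}G_{32}L_2^{-1}G_{21}L_1^{-1}$ and of terms that do not involve $G_{32}$. So where $G_{21}$ is invertible, we may use $\Phi$ as a coordinate in place of $G_{32}$.

Let $\mathcal U$ be the open set of matrices $G$ for which $G_{21}$ is invertible and all lower left submatrices of $G_{31}$ have at least the rank that they have in $v$. For $G\in\mathcal U$ and $\eps\neq0$, the condition $1+\eps G\in\mathcal X$ reads
\begin{equation}\label{Eq:two}
G_{31}\in BvB,\qquad G_{31}+\eps\Phi\in M_w.
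\end{equation}
Taking $\eps=1$, we see that $\mathcal X\cap(1+\mathcal U)$ is the product of $BvB$, $M_w$, $\GL_n$ and an affine space. Over $\Z$ it is integral and flat. Its closure is an irreducible component of $\mathcal X$, so it is stable under the Borel subgroup, and it is therefore a Schubert scheme $X_{w',\Z}$. Thus $\mathcal X$ and $X_{w'}$ agree on $1+\mathcal U$ over every $R$.

It follows that the closure of the locus $\eps\neq0$ in the subscheme \eqref{Eq:two} of $\mathcal U\times\A^1$ is open in $D(E_\bullet,X_{w'})$. Pull back along the smooth morphism $B\times B\to BvB$, writing $G_{31}=b_1vb_2$ and $\Phi=b_1\Phi'b_2$. The conditions \eqref{Eq:two} become $v+\eps\Phi'\in M_w$. So the pullback of the closure is the product of $D(v,M_w)$ with a smooth scheme surjecting onto $\Spec R$. Now set $\eps=0$.
\end{proof}

We turn to the particular commuting schemes that we need. Fix $\nu\geq1$ and a list of pairs $(s_k,t_k)$, $1\leq k\leq K$, with $0\leq s_k<t_k\leq\nu$ and $0=s_1\leq s_2\leq\cdots\leq s_K$. Repetitions are allowed. Let $\mathcal A$ be the affine space whose coordinates are
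\begin{itemize}
\item $3\times3$ matrices $A_1,\ldots,A_\nu$ and $y_0,\ldots,y_{\nu-1}$,
\item row vectors $q_{k,s}$ of length $3$, for $1\leq k\leq K$ and $s_k\leq s<t_k$,
\item scalars $r_1,\ldots,r_K$.
\end{itemize}
Write $A_{st}:=A_tA_{t-1}\cdots A_{s+1}$, with $A_{ss}=1$. Let $\mathcal S\subseteq\mathcal A$ be defined by the vanishing of all
\begin{equation}\label{Eq:S}
y_sA_{s\nu},\qquad\quad \sum_{s=s_k}^{t_k-1}q_{k,s}\,y_sA_{t_k\nu},\qquad\quad r_k\,q_{k,s}.
\end{equation}

\begin{prop}\label{P:grid}
The scheme $\mathcal S$ occurs in $Z_d$ for some $d$ with $|d|=O((\nu+K)^3)$.
\end{prop}

\begin{proof}
Let $h_s:=\#\{k\ |\ s_k\leq s\}$, so that $k\leq h_s$ if and only if $s_k\leq s$. Choose distinct integers $e_k\in[\nu+1,\nu+K]$ that decrease as $(t_k,k)$ increases lexicographically. Let $o\in Z_d$ be the direct sum of the following rectangles:
\begin{align*}
\mathsf A_s&=\{s\}\times\{0\} &&(0\leq s\leq\nu,\ \text{three copies}),\\
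\mathsf Y_s&=[s+1,\nu]\times[1,h_s] &&(0\leq s<\nu,\ \text{three copies}),\\
\mathsf Q_k&=[t_k+1,e_k]\times[1,k] &&(1\leq k\leq K),\\
\mathsf R_k&=[t_k+1,e_k]\times[k+1,K+1] &&(1\leq k\leq K).
\end{align*}
This defines $d$, and the bound on $|d|$ is clear. We claim that the ordered pairs contributing to $H^1$ of \eqref{Eq:complex} are exactly
\begin{equation}\label{Eq:H1}
(\mathsf A_{s-1},\mathsf A_s),\qquad(\mathsf A_\nu,\mathsf Y_s),\qquad(\mathsf Y_s,\mathsf Q_k)\ \text{ for } s_k\leq s<t_k,\qquad(\mathsf Q_k,\mathsf R_k).
\end{equation}
We use Lemma \ref{L:Kunneth} and \eqref{Eq:intervals}. Consider first the pairs that involve row $0$. A vertical $\Hom$ exists only between two of the $\mathsf A_s$, and this gives the first family. A vertical $\Ext$ exists only from $\mathsf A_s$ to some $\mathsf Y_{s'}$ or $\mathsf Q_k$. A horizontal $\Hom$ then requires the target to end in column $s$, and this gives the second family.

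Now consider the pairs above row $0$. The intervals $[t_k+1,e_k]$ are nested, so a horizontal $\Ext$ exists only from $\mathsf Y_s$ to $\mathsf Q_k$ or $\mathsf R_k$ with $s<t_k$. There is no vertical $\Hom$ from $\mathsf Y_s$ to $\mathsf R_k$, and there is one to $\mathsf Q_k$ exactly when $k\leq h_s$. This gives the third family. A vertical $\Ext$ must have target $\mathsf R_k$, and source some $\mathsf Y_s$ or some $\mathsf Q_l$ with $l\geq k$. There is no horizontal $\Hom$ from $\mathsf Y_s$ to $\mathsf R_k$, since $\nu<e_k$. One from $\mathsf Q_l$ requires $t_k\leq t_l$ and $e_k\leq e_l$, which forces $l=k$. This proves the claim.

Define $\sigma:\mathcal A\to\Rep_d$ by adding the following maps to $o$:
\begin{itemize}
\item $A_s$ on the horizontal edge from $\mathsf A_{s-1}$ to $\mathsf A_s$;
\item $y_sA_{x\nu}$ on the vertical edge from $\mathsf A_x$ to $\mathsf Y_s$, for $s<x\leq\nu$;
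\item $q_{k,s}$ from $\mathsf Y_s$ to $\mathsf Q_k$, on the horizontal edges from column $t_k$ to column $t_k+1$ in rows $1,\ldots,k$;
\item $r_k$ from $\mathsf Q_k$ to $\mathsf R_k$, on the vertical edges from row $k$ to row $k+1$ in columns $t_k+1,\ldots,e_k$.
\end{itemize}
By \eqref{Eq:H1}, the differential of $\sigma$ at $0$ maps onto $H^1$ over every field. The nonzero blocks of $\mu\circ\sigma$ are, up to sign, the three families \eqref{Eq:S}. They are the blocks
$$\mathsf A_s\to\mathsf Y_s\ \text{ of }\mu_{(s,0)},\qquad \mathsf A_{t_k}\to\mathsf Q_k\ \text{ of }\mu_{(t_k,0)},\qquad \mathsf Y_s\to\mathsf R_k\ \text{ of }\mu_{(t_k,k)}.$$
Each of these positions represents the generator of $\Ext\otimes\Ext$ for its pair of rectangles. So if $f$ denotes the list of all entries of \eqref{Eq:S}, then $\mu\circ\sigma=\sum f_l\theta_l$, where the constant vectors $\theta_l\in\mathcal F_d$ are linearly independent modulo $\im d\mu_o$ over every field.

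Fix a point of $\Spec R$, with residue field $\kappa$. Choose a coordinate subspace $\mathcal C\subseteq\Rep_d$ that is complementary to $\ker d\mu_o$ over $\kappa$. The morphism
$$G_d\times\mathcal A\times\mathcal C\to\Rep_d,\qquad(g,\alpha,\eta)\mapsto g\cdot(\sigma(\alpha)+\eta),$$
has surjective differential at the $\kappa$-point $(1,0,0)$, so it is smooth there. Let $\mfm$ be the maximal ideal of the local ring of $\mathcal A\times\mathcal C$ at $(0,0)$. Since $\mu$ is quadratic,
$$\mu(\sigma(\alpha)+\eta)\equiv\sum f_l(\alpha)\theta_l+d\mu_o(\eta)\pmod{\mfm\cdot(\eta)}.$$
By the independence of the $\theta_l$ and Nakayama's lemma, the entries of the left side generate the ideal $(f,\eta)$. So the preimage of $Z_d$ is $G_d\times\mathcal S\times0$ near $(1,0,0)$. Hence an open neighborhood $\mathcal S^\circ$ of the zero section of $\mathcal S$ occurs in $Z_d$.

Finally, the equations \eqref{Eq:S} are homogeneous. The scheme $\{(\lambda,\alpha)\in\mathbb G_m\times\mathcal S\ |\ \lambda\alpha\in\mathcal S^\circ\}$ is smooth and surjective over $\mathcal S$, and it is smooth over $\mathcal S^\circ$. So $\mathcal S$ occurs in $\mathcal S^\circ$.
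\end{proof}

The last proposition is the heart of the construction. Given a configuration with $m$ vertices, let $\nu:=2m$, and take the pairs
\begin{equation}\label{Eq:pairs}
(0,2i)\ \text{ for } 1\leq i\leq m,\qquad\quad(2i-1,2j-1)\ \text{ for each edge } (i,j),\ i<j,
\end{equation}
each repeated eight times.

\begin{prop}\label{P:incidence}
With this choice, $C^m(\mathcal I,\A^{2m})$ occurs in $C(\mathcal S,\mathcal A)$.
\end{prop}

\begin{proof}
The coordinate ring of $D(\mathcal I,\A^{2m})$ is generated by $\tau$, the entries of the $U_i$, and the functions $\delta_{ij}/\tau$ for the edges $(i,j)$. Put $\Delta_i:=\diag(1,\tau,\tau)$ if $i$ is a line, and $\Delta_i:=\diag(1,1,\tau)$ if $i$ is a point. Matrices with index $i$ are divided into blocks in the same way as $\Delta_i$. Let $\Omega$ be the product of $D(\mathcal I,\A^{2m})$ with the smooth scheme that parametrizes
\begin{itemize}
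\item invertible block lower triangular matrices $L_1,\ldots,L_m$,
\item invertible matrices $\Gamma_1,\ldots,\Gamma_m$ with $(\Gamma_1)_{11}=1$,
\item matrices $\hat y_s$, row vectors $\hat q_{k,s}$, scalars $\hat r_k$, and a unit $\lambda$.
\end{itemize}
The scheme $\Omega$ is integral. We will find an open subscheme of $\Omega$ that is also open in $D(\mathcal S,\mathcal A)$.

\textbf{Step 1:} We define a morphism $\varphi:\Omega\to D(\mathcal S,\mathcal A)$. Let $\Gamma_0:=1$ and
$$T_{2i}:=\tau^i\Gamma_i,\qquad T_{2i-1}:=\tau^{i-1}L_i\Delta_iU_i,\qquad A_s:=T_sT_{s-1}^{-1}.$$
The matrices
\begin{equation}\label{Eq:A}
A_{2i-1}=L_i\Delta_iU_i\Gamma_{i-1}^{-1},\qquad A_{2i}=\Gamma_iU_i^{-1}(\tau\Delta_i^{-1})L_i^{-1}
\end{equation}
are regular on $\Omega$. For the $k$-th pair $(s_k,t_k)$, let $c_k:=i$ if it is $(0,2i)$, and $c_k:=j-i$ if it is $(2i-1,2j-1)$. Put $H_k:=\tau^{c_k}A_{s_kt_k}^{-1}$. In the first case $H_k=\Gamma_i^{-1}$. In the second case
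\begin{equation}\label{Eq:H}
H_k=L_i\Theta L_j^{-1},\qquad\Theta:=\Delta_iU_iU_j^{-1}\Delta_j^{-1}=\begin{pmatrix}1&*&\delta_{ij}/\tau\\0&\tau&*\\0&0&1\end{pmatrix},
\end{equation}
where the stars are polynomials in the entries of $U_i$ and $U_j$. So $H_k$ is regular on $\Omega$ and has rank at least two everywhere. Now set
$$\eps:=\lambda\tau^m,\qquad y_s:=\lambda\hat y_sT_s\Gamma_m^{-1},\qquad q_{k,s}:=\tau^{c_k}\hat q_{k,s},\qquad r_k:=\lambda\tau^{m-c_k}\hat r_k.$$
Note that $y_s=\eps\hat y_sA_{s\nu}^{-1}$ and $A_{s\nu}^{-1}A_{t_k\nu}=A_{s_ks}A_{s_kt_k}^{-1}$. Hence the three families \eqref{Eq:S}, divided by $\eps$, are the regular functions
\begin{equation}\label{Eq:known}
\hat y_s,\qquad\quad\beta_kH_k,\qquad\quad\hat r_k\hat q_{k,s},\qquad\text{where}\quad\beta_k:=\sum_{s=s_k}^{t_k-1}\hat q_{k,s}\,\hat y_sA_{s_ks}.
\end{equation}
This defines $\varphi$. Over $\tau\neq0$ it is an open immersion into $\mathcal A\times\mathbb G_m$. Indeed, $\tau=(A_{02})_{11}$, the $\Gamma_i$ are determined by $A_{0,2i}$, the $L_i$ and $U_i$ are determined by the block LU decomposition of $A_{0,2i-1}$, and we can then solve for $\lambda,\hat y_s,\hat q_{k,s},\hat r_k$. In particular $\varphi$ is birational.

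\textbf{Step 2:} Fix a geometric point of $D(\mathcal I,\A^{2m})$ with $\tau=0$. We choose a point $\omega\in\Omega$ above it. Let all $L_i,\Gamma_i,\hat y_s,\hat r_k$ and $\lambda$ equal $1$, let $\hat q_{k,s}=0$ for $s>s_k$, and let the vectors $\hat q_{k,s_k}=\beta_k(\omega)$ be general. Let $\cO$ be the local ring of $D(\mathcal S,\mathcal A)$ at $\varphi(\omega)$. It is a subring of $\cO_{\Omega,\omega}$, and an element of $\cO$ that does not vanish at $\omega$ is a unit of $\cO$. By construction, $\cO$ contains the entries of $A_s$, of $y_s$, and of the three families \eqref{Eq:known}. We will show that $\cO=\cO_{\Omega,\omega}$.

We first show that $\cO$ contains the ratios of the entries of each $H=H_k$, the denominator being any entry that is nonzero at $\omega$. The vectors $\beta_kH$ and $\hat r_k\beta_k$ have entries in $\cO$. So the linear system
\begin{equation}\label{Eq:system}
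(\hat r_k\beta_kH')\wedge(\beta_kH)=0
\end{equation}
for an unknown matrix $H'$ has coefficients in $\cO$, where $k$ runs over the eight copies of the given pair. It has the solution $H'=H$.

Over an algebraically closed field, suppose that $\rank H\geq2$ and that $\beta H'\wedge\beta H=0$ for all $\beta$. Then $\beta H'=\rho(\beta)\beta H$ whenever $\beta H\neq0$. By linearity, $\rho$ takes the same value on any two vectors with independent images, so $H'$ is a multiple of $H$. Consequently each further general $\beta$ lowers the dimension of the solution space until it is one. The system \eqref{Eq:system} therefore has rank eight at $\omega$, and Cramer's rule gives the assertion.

\textbf{Step 3:} We recover the coordinates of $\Omega$. Put $\gamma_i:=(\Gamma_i)_{11}$ and $\kappa_i:=\gamma_i/\gamma_{i-1}$. These are units at $\omega$, and $\kappa_1=1$. By Step 2 for the pair $(0,2i)$, the matrix $\Gamma_i^0:=\Gamma_i/\gamma_i$ has entries in $\cO$. Also $\tau=(A_{02})_{11}\in\cO$. Using block notation, put $L_i^0:=L_i\diag(\gamma_{i-1},\gamma_i)^{-1}$. Then \eqref{Eq:A} becomes
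$$A_{2i-1}\Gamma_{i-1}^0=L_i^0\diag(1,\tau\kappa_i)\,U_i,\qquad U_i(\Gamma_i^0)^{-1}A_{2i}=\diag(\tau\kappa_i,1)(L_i^0)^{-1}.$$
The first equation shows that $U_i$ and the first block column of $L_i^0$ have entries in $\cO$. The lower right block of the second then shows the same for the rest of $L_i^0$.

For an edge $(i,j)$, equation \eqref{Eq:H} gives
$$(L_i^0)^{-1}H_kL_j^0=\diag(\gamma_{i-1},\gamma_i,\gamma_i)\;\Theta\;\diag(\gamma_{j-1},\gamma_{j-1},\gamma_j)^{-1}.$$
By Step 2, this matrix is a unit times a matrix with entries in $\cO$. Dividing its entries $(3,3)$ and $(1,3)$ by its entry $(1,1)$, we obtain
$$\kappa_i/\kappa_j\in\cO\qquad\text{and}\qquad\kappa_j^{-1}\,\delta_{ij}/\tau\in\cO.$$
The configuration is connected and $\kappa_1=1$, so every $\kappa_i$ lies in $\cO$. Hence so do the $\gamma_i$, the functions $\delta_{ij}/\tau$, and the entries of $\Gamma_i$, $L_i$ and $H_k$.

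Next, $\lambda\in\cO$ because $y_0=\lambda\hat y_0\Gamma_m^{-1}$. The vector $\beta_kH_k$ is nonzero at $\omega$, and both it and $(\hat r_k\beta_k)H_k$ have entries in $\cO$. So $\hat r_k\in\cO$, and then $\hat q_{k,s}$ has entries in $\cO$ by \eqref{Eq:known}. This proves $\cO=\cO_{\Omega,\omega}$.

Thus $\varphi$ is an open immersion near $\omega$, and there the equation $\eps=0$ is equivalent to $\tau^m=0$. As the point chosen in Step 2 varies, these open subschemes of $C(\mathcal S,\mathcal A)$ are smooth over $C^m(\mathcal I,\A^{2m})$ and their images cover it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
Take a presentation of $Y$ of size $L$, and let $m\geq cL$ and the configuration be as in Lemma \ref{L:Staudt}. Define $\mathcal S$ by \eqref{Eq:pairs}, so that $\nu=2m$ and $K\leq32m$. Take $d$ from Proposition \ref{P:grid}, $v$ and $w$ from Proposition \ref{P:ADHM}, and $w'$ from Proposition \ref{P:identity}. Over every $R$, each scheme in the list
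$$C^m(Y,\A^k),\quad C^m(\mathcal I,\A^{2m}),\quad C(\mathcal S,\mathcal A),\quad C(Z_d,\Rep_d),\quad C(v,M_w),\quad C_{w',R}$$
occurs in the next. The first and third steps use Lemma \ref{L:intrinsic}, and the second is Proposition \ref{P:incidence}. The permutation $w'$ has size $6|d|=O(m^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $Y=\Spec\Z/N\subseteq\A^0_\Z$. The binary expansion of $N$ gives a presentation of size $O(\log N)$, so the preceding proof applies with $m=O(\log N)$. We obtain a permutation $w$ of size $O((\log N)^3)$ such that
$$C^m(Y,\A^0_\Z)=\Spec\Z[\tau,t]/(\tau t-N,\ \tau^m)$$
occurs in $C_{w,\Z}$. Here $N^m=0$, so for each prime $p$ dividing $N$ the part lying over $p$ is open, and it is nonempty. Smooth morphisms are open, so a nonempty open subset of $C_{w,\Z}$ lies over $p$. Now apply Lemma \ref{L:jump}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cones}]
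Smooth morphisms preserve the lengths of the local rings at generic points, and they commute with passing to the reduced scheme. For part (1), take $Y=\A^0$, so that $C^m(Y_\K,\A^0_\K)=\Spec\K[\tau]/(\tau^m)$. For part (2), the reduction of $C^m(Y_\K,\A^k_\K)$ is the normal bundle of $Y_\K$, which is smooth and surjective over $Y_\K$.
\end{proof}

\section{Examples}

We illustrate the construction with three examples. The first is small enough to check directly.

\begin{example}
Let $d$ equal $1$ at $(0,0)$, $(1,0)$ and $(1,1)$, and $0$ elsewhere. Then $Z_d=\{ba=0\}\subset\A^2$, and its normal cone is $\{ba=0\}\times\A^1$. In Proposition \ref{P:ADHM}, the nonzero modules $F_z$ have ranks $1,1,2,1,1$ and sit at
$$z=(-1,-1),\quad(0,-1),\quad(0,0),\quad(1,0),\quad(1,1).$$
Using this order in both source and target, we get $v=123456$ and $w=564231$. On lower unitriangular matrices $g$, the variety $X_w$ is defined by $g_{61}=0$ and by the vanishing of the minor with rows $3,4,5,6$ and columns $1,2,3,4$. The terms of lowest degree in this minor are $\pm(g_{51}g_{62}-g_{52}g_{61})$. Hence
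$$C_{w,R}=\{g_{61}=0,\ \ g_{51}g_{62}=0\},$$
which is the product of $\{ba=0\}$ with an affine space.
\end{example}

\begin{example}
Take the configuration with one line, one point and one edge. Then $m=2$ and $\mathcal I$ is a smooth hypersurface, so $C^2(\mathcal I,\A^4)$ is a smooth scheme doubled. The resulting tangent cone has a component of multiplicity two over every field. The source of the nilpotents is the relation $\eps=\lambda\tau^2$. Along this component the products $A_2A_1$ and $A_4A_3$ vanish to order $\tau$, while the equations \eqref{Eq:S} vanish to order $\tau^2$. It is the edge that ties the two orders of vanishing together, through the function $\kappa_1/\kappa_2$ in the proof of Proposition \ref{P:incidence}.
\end{example}

\begin{example}\label{Ex:Fano}
Take the Fano configuration, with seven points, seven lines and $21$ edges. Suppose four of the points are $[1:0:0]$, $[0:1:0]$, $[0:0:1]$ and $[1:1:1]$. Six of the lines join these in pairs, and the other three points are $[1:1:0]$, $[1:0:1]$ and $[0:1:1]$. These lie on the seventh line exactly when $2=0$. So $\Spec\F_2$ occurs in $\mathcal I$, and the construction gives a permutation $w$ with
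$$\mult_2(w)>\mult_0(w).$$
Here $m=14$, $\nu=28$ and $K=280$. Adding the areas of the rectangles in Proposition \ref{P:grid} gives $|d|<2.5\cdot10^7$, so $w\in\mfS_n$ with $n<1.5\cdot10^8$. We have made no attempt to reduce this number, and we do not know the smallest $n$ for which a multiplicity in $\Fl(n)$ depends on the characteristic.
\end{example}

\end{document}
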